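# Pinching and compactness: sharp and intrinsic extensions of Hamilton's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamilton proved that a complete strictly convex hypersurface with uniformly comparable principal curvatures is compact. We show that it suffices to compare the two smallest principal curvatures, and we determine exactly how fast their ratio may decay. We then prove, in every dimension $n\ge3$, that a complete manifold with nonnegative complex sectional curvature and pinched Ricci curvature is compact or flat. The same holds for positive sectional curvature in odd dimensions, and for nonnegative sectional curvature with nearly Euclidean volume growth. The main tool is an optimal gap theorem for nonnegative sectional curvature, proved by counting geodesics of index zero and one.

## 1. Introduction

Manifolds are smooth and connected. We write $R$ for scalar curvature, $|E|$ for volume, and $\omega_n$ for the volume of the Euclidean unit ball. The principal curvatures of a hypersurface are $\kappa_1\le\dots\le\kappa_n$. We set
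$$Q(x,r)=\frac{r^2}{|B(x,r)|}\int_{B(x,r)}R,\qquad \operatorname{AVR}(M)=\lim_{r\to\infty}\frac{|B(x,r)|}{\omega_nr^n}.$$

### Previous results

**Hypersurfaces.** Hamilton [H] proved that a complete strictly convex hypersurface of $\mathbb R^{n+1}$, $n\ge2$, is compact if $\kappa_1\ge\alpha\kappa_n$ for a constant $\alpha>0$. Bourni, Langford and Lynch [BLL] proved by mean curvature flow that a weakly convex pinched hypersurface of bounded curvature is compact or a hyperplane. Cheng and Lu [CLu] gave a flow proof without the curvature bound. Ni [N2] allowed a decaying pinching function with $\varrho\,\alpha(\varrho)\to\infty$. Here $\varrho$ is distance in Hamilton's conformal metric, which grows like $\log\log|X|$.

**Intrinsic pinching.** The Hamilton–Ni problem [N2] asks whether a complete manifold of dimension $n\ge3$ satisfying
$$\operatorname{Ric}\ge\varepsilon Rg\ge0\quad\text{for some }\varepsilon>0\tag{P}$$
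is compact or Ricci-flat. The answer is yes for $n=3$ [L, DSS, LT] and for Kähler manifolds ([DJ]; see also [LN, Y]). In higher dimensions, Deruelle, Lee, Schulze, Simon and Topping [DLSST] proved that PIC1-pinched manifolds are compact or flat. This extends results of Chen–Zhu, Ni–Wu, Brendle–Schoen and Lee–Topping. For $n\ge4$, PIC1 pinching is stronger than (P), even when the curvature operator is nonnegative; consider the curvature tensor of $S^2\times S^{n-2}$.

**Gap theorems.** Ni [N1] proved that a complete noncompact Kähler manifold with nonnegative bisectional curvature and $Q(p,r)\to0$ is flat. Riemannian analogues were obtained in dimension three by Chan, Lee and Li [CLL], and for nonnegative complex sectional curvature by Chan and Lee [CL]. Hu [Hu] estimates scalar curvature integrals in terms of volume deficits when $\sec\ge0$ and the volume growth is Euclidean.

### New results

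**Theorem A.** *Let $n\ge2$, and let $M\subset\mathbb R^{n+1}$ be the smooth boundary of a closed convex set with nonempty interior, with $\kappa_1>0$ at some point. Let $\alpha:[0,\infty)\to[0,1]$ be Borel. Suppose that*
$$\kappa_1(X)\ge\alpha(|X|)\,\kappa_2(X)\ \text{ outside a compact set},\qquad\int_1^\infty\frac{\alpha(r)}r\,dr=\infty .$$
*Then $M$ is compact.*

*Conversely, if $\alpha$ is nonincreasing and the integral converges, there is a strictly convex entire graph satisfying $\kappa_1\ge\alpha(|X|)\kappa_n$ everywhere.*

This contains the theorems of [H, BLL, CLu]. It puts no condition on $\kappa_3,\dots,\kappa_n$, and it allows $\alpha(r)=1/\log r$ for large $r$.

**Theorem B.** *Let $(M^n,g)$, $n\ge3$, be complete, with $\sec\ge0$, and satisfy (P). Then $M$ is compact or flat in each of the following cases.*

*(a) The complex sectional curvature is nonnegative; for example, the curvature operator is nonnegative.*

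*(b) The dimension $n$ is odd and $\sec>0$.*

*(c) $\limsup_{r\to\infty}r^{-n+c_n\varepsilon}|B(p,r)|=\infty$, where $c_n>0$ depends only on $n$; for example, $\operatorname{AVR}(M)>0$.*

No upper curvature bound is assumed, and (a) and (b) have no volume hypothesis. Convex hypersurfaces have nonnegative curvature operator, so (a) is an intrinsic generalization of Hamilton's theorem for $n\ge3$. Theorem B is new for $n\ge4$.

**Theorem C.** *Let $(M^n,g)$, $n\ge2$, be complete and noncompact with $\sec\ge0$, and let $\widetilde M$ be its universal cover. There is $c(n)>0$ such that, for every $p\in M$,*
$$\liminf_{r\to\infty}Q(p,r)\ge c(n)\big(1-\operatorname{AVR}(\widetilde M)\big)^{n+1}.$$
*In particular, if $\liminf_{r\to\infty} Q(p,r)=0$, then $M$ is flat.*

Theorem C needs only $\sec\ge0$, in any dimension and with any volume growth. Its flatness criterion is optimal, because smoothed circular cones have arbitrarily small positive $\lim Q$.

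We do not settle the Hamilton–Ni problem in general, nor for $\sec\ge0$ outside cases (a)–(c).

## 2. Proof of Theorem A

Suppose $M=\partial\Omega$ is noncompact. Let $\nu$ be the outward normal, $A\ge0$ the second fundamental form, and $\sigma_k$ the $k$th elementary symmetric function of the $\kappa_i$. Put $\rho=|X|$ and $M_r=M\cap\{\rho\le r\}$. Constants in this section may depend on $M$.

The Newton tensor $T_k\ge0$ has eigenvalue $\sigma_k(\kappa_1,\dots,\widehat{\kappa_i},\dots,\kappa_n)$ in the $i$th principal direction. It satisfies [R]
$$\operatorname{div}T_k=0,\qquad\operatorname{tr}T_k=(n-k)\sigma_k,\qquad\langle T_k,A\rangle=(k+1)\sigma_{k+1}.$$

**Curvature integrals.** By convexity, $(X,t)\mapsto X+t\nu$ maps $M_r\times(0,r)$ injectively into the ball of radius $2r$. Its Jacobian is $\sum_k t^k\sigma_k$. Hence
$$\int_{M_r}\sigma_k\le Cr^{n-k}\qquad(0\le k\le n).\tag{2.1}$$
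In particular $\int_M\sigma_n<\infty$, and so $\int_{M_r}\rho\,\sigma_n=o(r)$.

Since $\Omega$ is unbounded, there is a unit vector $e$ with $\Omega+te\subset\Omega$ for all $t\ge0$. Then $\langle e,\nu\rangle\le0$. If equality holds at $X$, the ray $X+te$ lies in $M$, so the inequality is strict wherever $\kappa_1>0$. Integrate
$$\operatorname{div}(T_{n-1}e^\top)=-n\langle e,\nu\rangle\sigma_n$$
against a cutoff that equals $1$ on $M_{r/2}$ and vanishes outside $M_r$. For large $r$ this gives
$$0<c\le n\int_{M_{r/2}}|\langle e,\nu\rangle|\,\sigma_n\le\frac2r\int_{M_r}\sigma_{n-1}.\tag{2.2}$$

**Fluxes.** For a regular value $r$ of $\rho$, put
$$F_k(r)=\int_{\{\rho=r\}}\frac{T_k(\nabla\rho,\nabla\rho)}{|\nabla\rho|}.$$
Since $\nabla^2(\rho^2/2)=g-\langle X,\nu\rangle A$, the divergence theorem gives
$$rF_k(r)=\int_{M_r}\big((n-k)\sigma_k-(k+1)\langle X,\nu\rangle\sigma_{k+1}\big).$$
For any fixed $X_0\in\Omega$ we have $-|X_0|\le\langle X,\nu\rangle\le\rho$. Thus (2.1) and (2.2) imply, for large regular $r$,
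$$F_{n-1}(r)\ge c,\qquad F_{n-2}(r)\le Cr.\tag{2.3}$$

**Pinching.** At a point where $\kappa_1\ge\alpha\kappa_2$, we claim that
$$\alpha\,T_{n-1}^2\le\sigma_nT_{n-2}.\tag{2.4}$$
If $\kappa_1=0$, then $\alpha=0$ or $\kappa_2=0$, and the left side vanishes. Otherwise put $r_i=1/\kappa_i$. The eigenvalues of $T_{n-1}$ and $T_{n-2}$ are $\sigma_nr_i$ and $\sigma_nr_i\sum_{j\ne i}r_j$. So (2.4) says that $\alpha r_i\le\sum_{j\ne i}r_j$ for each $i$. This holds because $\alpha r_1\le r_2$ and $r_i\le r_1$.

Since $|\nabla\rho|\le1$, (2.4) gives
$$\alpha\,T_{n-1}(\nabla\rho,\nabla\rho)^2\le\sigma_nT_{n-2}(\nabla\rho,\nabla\rho).$$
By Cauchy–Schwarz,
$$\alpha(r)F_{n-1}(r)^2\le F_{n-2}(r)\int_{\{\rho=r\}}\frac{\sigma_n}{|\nabla\rho|}.$$
Now (2.3), Sard's theorem and the coarea formula give, for large $r_0$,
$$\int_{r_0}^\infty\frac{\alpha(r)}r\,dr\le C\int_M\sigma_n<\infty .$$
This contradiction proves compactness.

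**Sharpness.** Let $\alpha$ be nonincreasing, with convergent integral. Choose a smooth $\beta:[0,\infty)\to(0,1]$ such that $\beta\ge\alpha$, $\beta=1$ near $0$, and $\int_1^\infty\beta(t)\,dt/t<\infty$. Define
$$w(t)=\frac12\exp\Big(-\int_t^\infty\beta(s)\frac{ds}s\Big),\qquad f(t)=\int_0^t\frac{w}{\sqrt{1-w^2}}.$$
Near $0$ the function $w$ is linear, so the graph of $f(|x|)$ is smooth. At $|x|=t$ its principal curvatures are $w'=\beta w/t$, once, and $w/t$, with multiplicity $n-1$. Thus $\kappa_1=\beta(|x|)\kappa_n\ge\alpha(|X|)\kappa_n$. ∎

## 3. Counting geodesics: proof of Theorem C

From now on $M$ is complete and noncompact, with $\sec\ge0$. We use Bishop–Gromov comparison freely.

For $v\in T_xM$ let $\gamma_v(t)=\exp_x(tv)$, $0\le t\le1$, and put
$$J(v)=|\det d(\exp_x)_v|,\qquad\tau(v)=\int_0^1t(1-t)\operatorname{Ric}(\gamma_v',\gamma_v')\,dt.$$
The next lemma is a form of the Gel'fand–Yaglom formula [GY].

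**Lemma 3.1.** *There is a finite or countable family of numbers $\lambda_i>0$ such that*
$$\sum_i\lambda_i=\tau(v),\qquad J(v)=\prod_i|1-\lambda_i|,\qquad\operatorname{index}(\gamma_v)=\#\{i:\lambda_i>1\}.$$

*Proof.* In a parallel orthonormal frame, the Jacobi equation is $y''+Py=0$, where $P\ge0$ and $\operatorname{tr}P=\operatorname{Ric}(\gamma_v',\gamma_v')$. Give $H_0^1([0,1],\mathbb R^n)$ the inner product $\int\langle y_1',y_2'\rangle$. The form $\int\langle Py_1,y_2\rangle$ defines a compact operator $K\ge0$, and the index form is $I-K$. Let $\lambda_i$ be the nonzero eigenvalues of $K$, with multiplicity. The index formula follows.

For $z\in\mathbb C$, solve $Y''+zPY=0$ with $Y(0)=0$ and $Y'(0)=I$, and set $f(z)=\det Y(1)$. This is an entire function of order at most $1/2$, with $f(0)=1$ and $|f(1)|=J(v)$. Its zeros are exactly the numbers $1/\lambda_i$.

We check their multiplicities. At a zero, let $E=\ker Y(1)$; its dimension is the multiplicity of the eigenvalue. The Wronskian identity $Y^TY'=(Y')^TY$ shows that $Y'(1)$ maps $E$ isomorphically onto $(\operatorname{im}Y(1))^\perp$. Differentiating the equation in $z$ and integrating by parts gives
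$$\langle\partial_zY(1)w,\,Y'(1)w\rangle=\int_0^1\langle PYw,Yw\rangle=\frac1z\int_0^1|Y'w|^2>0\qquad(0\ne w\in E).$$
So $\partial_zY(1)$ maps $E$ isomorphically onto the cokernel of $Y(1)$, and $f$ vanishes to order exactly $\dim E$.

Hadamard's factorization theorem now gives $f(z)=\prod_i(1-\lambda_iz)$. Finally, $\partial_zY(1)|_{z=0}=-\int_0^1t(1-t)P\,dt$, so $\sum_i\lambda_i=-f'(0)=\tau(v)$. ∎

The lemma has three consequences.

- If $\gamma_v$ is nondegenerate of index $0$, then $J\ge1-\tau$.
- If $\gamma_v$ is degenerate or has positive index, then $\tau\ge1$.
- If $\gamma_v$ has index $1$, then $J\le\max_i\lambda_i-1\le\tau$.

Let $N_i(x,y;L)$ be the number of nondegenerate geodesics from $x$ to $y$ with index $i$ and length at most $L$. Put $\mathcal E(x,L)=\int_{|v|\le L}\tau(v)\,dv$. Applying the area formula to $\exp_x$, as in Berger–Bott [BB], we obtain
$$\int_MN_0(x,y;L)\,dy\ge\omega_nL^n-\mathcal E(x,L),\qquad\int_MN_1(x,y;L)\,dy\le\mathcal E(x,L).\tag{3.1}$$
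The geodesic flow preserves Liouville measure and $\operatorname{Ric}\ge0$, so
$$\int_{B(z,a)}\mathcal E(x,L)\,dx\le\omega_nL^{n+2}\int_{B(z,a+L)}R.\tag{3.2}$$

Call two Lipschitz paths *$L$-homotopic* if they are homotopic with fixed endpoints through paths of length at most $L$. A loop is *$L$-contractible* if it is $L$-homotopic to the constant loop. Almost every $y$ is a regular value of $\exp_x$. For such $y$, Morse theory [M, §§16–17] gives the following facts about paths from $x$ to $y$.

**(M1)** If $k$ distinct geodesics of index zero are mutually $L$-homotopic, then $N_1(x,y;L)\ge k-1$.

**(M2)** Every path of length at most $L$ is $L$-homotopic to a geodesic of index zero.

Indeed, for $L'$ slightly larger than $L$, the paths of energy at most $L'^2$ have the homotopy type of a finite complex. It has one $i$-cell for each geodesic of index $i$ and length at most $L$. Inscribing broken geodesics and reparametrizing turns an $L$-homotopy into a path in this sublevel set. A connected complex with at least $k$ vertices has at least $k-1$ edges, which gives (M1). For (M2), minimize energy over the component of the given path in the space of broken geodesics of energy at most $L^2$.

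**Proof of Theorem C.** Volume comparison shows that $\liminf_{r\to\infty}Q(p,r)$ is independent of $p$.

Suppose first that $M$ is simply connected, and take $p$ in a soul $S$ [CG]. We claim that, for some $C_0$, every loop at $p$ of length $\ell$ is $(\ell+C_0)$-contractible.

Sharafutdinov [S] constructed a strong deformation retraction of $M$ onto $S$ through $1$-Lipschitz maps. We may therefore assume that the loop lies in $S$. Since $S$ is compact and simply connected, there is $C_0$ such that any two paths in $S$ with common endpoints and length at most $\operatorname{diam}S+1$ are $C_0$-homotopic. Replacing an initial subpath of length $\operatorname{diam}S+1$ by a minimizing geodesic shortens a loop by at least $1$. Iterating proves the claim.

Let $r\ge C_0$, $x\in B(p,r)$ and $d(x,y)\le r$. Fix minimizing paths $\sigma_x,\sigma_y$ from $p$ to $x,y$. Any path $\gamma$ from $x$ to $y$ of length at most $r$ admits $8r$-homotopies
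$$\gamma\sim\sigma_x^{-1}(\sigma_x\gamma\sigma_y^{-1})\sigma_y\sim\sigma_x^{-1}\sigma_y.$$
By (M1), $N_0(x,y;r)\le1+N_1(x,y;8r)$ for almost every such $y$. Also $N_0(x,y;r)=0$ when $d(x,y)>r$. Hence (3.1) gives
$$\omega_nr^n-|B(x,r)|\le2\,\mathcal E(x,8r).$$
Average over $x\in B(p,\delta r)$, where $0<\delta\le1$, and use (3.2):
$$1-\frac{|B(p,(1+\delta)r)|}{\omega_nr^n}\le C(n)\,\delta^{-n}Q(p,9r).$$
We may assume $a=\operatorname{AVR}(M)<1$. Take $\delta=(1-a)/(4n)$. As $r\to\infty$, the left side tends to $1-(1+\delta)^na\ge(1-a)/2$. This proves the inequality.

In general, let $\tilde p\in\widetilde M$ lie over $p$, and let $k(x,r)$ count the lifts of $x$ in $B(\tilde p,r)$. We compare averages as in [KW]. Path lifting gives $k(x,r)\le k(y,3r)$ for $x,y\in B(p,r)$. Integrating in $y$ gives
$$k(x,r)\,|B(p,r)|\le|B(\tilde p,3r)|\le3^n|B(\tilde p,r)|.$$
Thus $Q(\tilde p,r)\le3^nQ(p,r)$, and the inequality follows from the simply connected case. Finally, $\operatorname{AVR}(\widetilde M)=1$ only if $\widetilde M$ is Euclidean. ∎

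## 4. Consequences of Ricci pinching

Fix $p\in M$ and put
$$d=d(p,\cdot),\quad u=\tfrac12d^2,\quad B_r=B(p,r),\quad V(r)=|B_r|,\quad\theta(r)=\frac{V(r)}{r^n},\quad m(r)=\int_{B_r}R.$$

### 4.1. Convex functions

The facts in this subsection are standard and use only $\sec\ge0$. Hessian bounds for nonsmooth functions are meant along geodesics. By comparison, $\nabla^2u\le g$.

For a ray $\gamma$ from $p$, let $b_\gamma=\lim_{t\to\infty}(t-d(\cdot,\gamma(t)))$, and let $b=\sup_\gamma b_\gamma$. These functions are convex and $1$-Lipschitz, and vanish at $p$ [CG].

Moreover, $b/d\to1$ at infinity. Indeed, minimizing segments from $p$ to points $x_i\to\infty$ subconverge to a ray $\gamma$. If $\vartheta_i\to0$ are their angles with $\gamma$, Toponogov's theorem gives $b_\gamma(x_i)\ge d(x_i)\cos\vartheta_i$.

Let $\xi$ be a subgradient of $b$ at $x$, and let $e$ be the final unit tangent of a minimizing segment from $p$ to $x$. Convexity gives
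$$|\xi|\le1,\qquad\langle\xi,e\rangle\ge b(x)/d(x).\tag{4.1}$$
Thus $|\nabla b-\nabla d|\to0$ uniformly at infinity, wherever these gradients exist. Upper semicontinuity of the subdifferential and a partition of unity also give a smooth vector field $Z$ outside a compact set with
$$|Z|\le1,\qquad\langle Z,\xi\rangle>\tfrac12\ \text{ for every subgradient $\xi$ of $b$}.\tag{4.2}$$

On a neighborhood of any compact set, Greene–Wu convolution [GW] gives smooth uniform approximations that preserve a one-sided Hessian bound up to an error tending to zero. We thus have $b_j\to b$ and $u_j\to u$ with
$$\nabla^2b_j\ge-\delta_jg,\qquad\nabla^2u_j\le(1+\delta_j)g,\qquad\delta_j\downarrow0.$$
These bounds imply that the gradients are uniformly bounded and converge almost everywhere. They also imply:
$$\text{if }x_j\to x,\text{ every limit point of }\nabla b_j(x_j)\text{ is a subgradient of $b$ at }x.\tag{4.3}$$

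### 4.2. An integral estimate

For the rest of this section assume (P) and $n\ge3$. Integrated Bochner identities for pairs of semiconcave functions appear in Lebedeva–Petrunin [LP]. We pair $u$ with the convex function $b$, so that the quadratic Hessian term has a favorable sign.

**Lemma 4.1.** *There is $r_0$ with the following property. Let $\varphi,\chi\ge0$ be compactly supported Lipschitz functions, with $\varphi=0$ on $B_{r_0}$ and $|\nabla\varphi|\le\chi$. Then*
$$\frac\varepsilon2\int\varphi\,d\,R\le\int\big(n\chi+\langle\nabla\chi,\nabla u\rangle\big).$$

*Proof.* Put $D_j=(1+\delta_j)g-\nabla^2u_j\ge0$ and $U_j=(\operatorname{tr}D_j)g-D_j$. Then $0\le U_j\le(\operatorname{tr}D_j)g$. The Ricci identity gives $\operatorname{div}U_j=\operatorname{Ric}(\nabla u_j,\cdot)$. Therefore
$$\begin{aligned}\int\varphi\operatorname{Ric}(\nabla u_j,\nabla b_j)&=-\int\varphi\langle U_j,\nabla^2b_j\rangle-\int U_j(\nabla\varphi,\nabla b_j)\\&\le(n-1)\delta_j\int\varphi\operatorname{tr}D_j+(1+o(1))\int\chi\operatorname{tr}D_j.\end{aligned}$$
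Integration by parts shows that $\int\chi\operatorname{tr}D_j\to\int(n\chi+\langle\nabla\chi,\nabla u\rangle)$. Likewise $\int\varphi\operatorname{tr}D_j$ is bounded. The left side converges to $\int\varphi\,d\operatorname{Ric}(\nabla d,\nabla b)$. Finally, outside a large ball,
$$\operatorname{Ric}(\nabla d,\nabla b)\ge\big(\varepsilon-|\nabla b-\nabla d|\big)R\ge\tfrac\varepsilon2R\quad\text{a.e.}\qquad∎$$

We apply the lemma with two choices of test functions.

**Annuli.** Take $\varphi=1$ on $B_{2r}\setminus B_r$, supported in $\{r/2\le d\le4r\}$, with $|\nabla\varphi|\le2/r$. Take $\chi=2/r$ on $B_{4r}$, decreasing linearly in $d$ to $0$ at $d=8r$. By the coarea formula, the right side in Lemma 4.1 equals
$$\frac1{2r^2}\int_{4r}^{8r}\big(nV(s)-sV'(s)\big)\,ds=-\frac1{2r^2}\int_{4r}^{8r}sV(s)(\log\theta)'(s)\,ds.$$
Hence, for large $r$,
$$m(2r)-m(r)\le\frac{C(n)}\varepsilon\,\lambda(r)\frac{V(r)}{r^2},\qquad\lambda(r):=\log\frac{\theta(4r)}{\theta(8r)}\in[0,n\log2].\tag{4.4}$$

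**Small distant balls.** Take $\varphi=1$ on $B(x,s)$, vanishing outside $B(x,2s)$, with $|\nabla\varphi|\le1/s$. Take $\chi=1/s$ on $B(x,2s)$, decreasing linearly to $0$ at distance $3s$ from $x$. Convexity of $b$ gives $\int\langle\nabla\chi,\nabla b\rangle\le0$. We may therefore replace $\nabla u$ in Lemma 4.1 by $\nabla u-d(x)\nabla b$. If $d(x)\to\infty$ and $s=o(d(x))$, this vector has norm $o(d(x))$ on $B(x,3s)$. Dividing by $d(x)$, we obtain
$$Q(x,s)\to0\quad\text{whenever}\quad d(x)\to\infty\ \text{ and }\ s/d(x)\to0.\tag{4.5}$$

### 4.3. Proof of Theorem B(c)

Suppose $M$ is noncompact and not flat. We prove that
$$V(r)=O(r^{n-c_n\varepsilon}).\tag{4.6}$$
Passing to the universal cover only increases the volumes of balls, so assume that $M$ is simply connected. Let $a=\operatorname{AVR}(M)<1$.

By Theorem C, $m(r)\ge\mu V(r)/r^2$ for large $r$, where $\mu=\frac12c(n)(1-a)^{n+1}$. With $K=C(n)/(\varepsilon\mu)$, estimate (4.4) gives
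$$m(2r)\le(1+K\lambda(r))\,m(r)\le e^{K\lambda(r)}m(r).$$
Thus $m(r)\theta(4r)^K$ is eventually nonincreasing along $r=2^i$. Since $m(r)\ge\mu\,\theta(4r)r^{n-2}$ and $\theta$ is nonincreasing,
$$\theta(r)^{K+1}=O(r^{2-n}).$$
As $n\ge3$, this forces $a=0$. So $\mu$ depends only on $n$. Tracing (P) at a point where $R>0$ gives $\varepsilon\le1/n$. Hence $(n-2)/(K+1)\ge c_n\varepsilon$, which proves (4.6). ∎

### 4.4. An upper bound for average curvature

**Lemma 4.2.** *Under (P), with $n\ge3$, we have $\liminf_{r\to\infty}Q(p,r)<\infty$.*

*Proof.* We may assume that $M$ is not flat. The tensor $G=\frac12Rg-\operatorname{Ric}$ is divergence free. Since $\sec\ge0$, it satisfies $0\le G\le\frac12Rg$.

Let $\beta=b_\gamma$ for one ray $\gamma$, so that $|\nabla\beta|=1$ almost everywhere. Fix a smooth function $h$ on $\mathbb R$ with $0<h'<1$ and $h''>0$. For smooth approximations $\beta_j$ as in §4.1,
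$$\operatorname{div}\big(G\nabla h(\beta_j)\big)\ge h''(\beta_j)\,G(\nabla\beta_j,\nabla\beta_j)-\delta_j\operatorname{tr}G.$$
Integrating against a cutoff and letting $j\to\infty$ gives
$$\int_{B_r}h''(\beta)\,G(\nabla\beta,\nabla\beta)\le\frac{m(2r)}{2r}.\tag{4.7}$$

Suppose that $G\nabla\beta=0$ almost everywhere. Then $\det G\equiv0$. Where $R>0$, the kernel of $G$ has dimension exactly one: otherwise two Ricci eigenvalues equal $R/2$ and the others vanish, contrary to (P). So on a small open set the kernel is spanned by a smooth unit field $E$, and $\nabla\beta=\pm E$ almost everywhere.

The gradient of a convex function is continuous on its set of differentiability. After shrinking the open set and choosing the sign of $E$, we therefore have $\nabla\beta=E$ almost everywhere, so $\beta$ is smooth there. Then
$$\nabla^2\beta\ge0,\qquad\nabla^2\beta(E,\cdot)=0,\qquad\langle G,\nabla^2\beta\rangle=\operatorname{div}(G\nabla\beta)=0.$$
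Since $G>0$ on $E^\perp$, we get $\nabla^2\beta=0$. Thus $E$ is parallel and $\operatorname{Ric}(E,E)=0$, contrary to (P).

The left side of (4.7) is therefore positive for large $r$, and it is nondecreasing. So $m(r)\ge cr$ for large $r$. Consequently $m(2r)\ge\frac32m(r)$ for arbitrarily large $r$. At these radii, (4.4) gives $m(r)\le2(m(2r)-m(r))\le CV(r)/r^2$. ∎

## 5. Proof of Theorem B(a)

Write $\sec^{\mathbb C}\ge-\delta$ if adding the curvature tensor of constant curvature $\delta$ makes the complex sectional curvature nonnegative. We use three published results.

**(F1)** A complete, noncompact, simply connected manifold with $\sec^{\mathbb C}\ge0$ is isometric to $S\times F$, where $S$ is its soul and $F$ is diffeomorphic to a Euclidean space [CW].

**(F2)** For $k\ge4$ and $v_0>0$ there are $t_0,C_0>0$ with the following property. Suppose a closed $k$-manifold has $\sec^{\mathbb C}\ge-\delta$, where $0\le\delta\le1$, and all its unit balls have volume at least $v_0$. Then its Ricci flow exists on $[0,t_0]$ and satisfies $\sec^{\mathbb C}\ge-C_0\delta$ and $|\mathrm{Rm}|\le C_0/t$ [BCW].

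**(F3)** On a closed manifold, Ricci flow preserves $\sec^{\mathbb C}\ge0$ [BS]. Such a flow satisfies the Harnack inequality [B], whose integrated form gives
$$R(x,t)\le2\exp\Big(\frac{d_t(x,y)^2}{2t}\Big)R(y,2t).$$

**Lemma 5.1.** *Let $k\ge4$ be even and $\Lambda\ge1$. Let $(N_j,h_j)$ be closed $k$-manifolds of Euler characteristic $2$ such that*
$$\sec^{\mathbb C}\ge-o(1),\qquad\operatorname{diam}N_j\le\Lambda,\qquad\int_{N_j}R\le\Lambda|N_j|,\qquad|N_j|\to w>0.$$
*Then $w\ge c(k,\Lambda)>0$.*

*Proof.* Under Ricci flow,
$$\frac d{dt}|N|=-\int R,\qquad\frac d{dt}\int R=\int\big(2|\operatorname{Ric}|^2-R^2\big)=-2\int\langle\operatorname{Ric},G\rangle .$$
If $\sec\ge-\delta$, both $\operatorname{Ric}+k^2\delta g$ and $G+k^2\delta g$ are nonnegative. Their inner product is then nonnegative, so
$$\frac d{dt}\int R\le k^3\delta\int R+2k^5\delta^2|N|.\tag{5.1}$$

By (F2), the flows from $h_j$ exist up to a common time $t_0\le1/(2\Lambda)$, which may depend on $w$. They have $\sec^{\mathbb C}\ge-o(1)$. By (5.1), $\int R\le\Lambda w+o(1)$ on $[0,t_0]$.

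At time $t_0$ the curvatures and diameters are uniformly bounded, and the volumes are at least $w/2-o(1)$. Shi's estimates and Cheeger–Gromov compactness give a smooth closed subsequential limit $(N,h)$. It has Euler characteristic $2$ and satisfies
$$\sec^{\mathbb C}\ge0,\qquad\operatorname{diam}N\le\Lambda,\qquad\int_NR\le\Lambda w,\qquad w/2\le|N|\le w.$$

Run the Ricci flow from $h$, and put $T=1/(8\Lambda)$. The diameter and $\int R$ are nonincreasing. Thus $|N|\ge w/4$ as long as the flow exists and $t\le2T$. Unit balls therefore keep a uniform lower volume bound, and repeated use of (F2) shows that the flow exists on $[0,2T]$.

At time $2T$ we have $\min R\le4\Lambda$. By (F3), $R\le C(k,\Lambda)$ everywhere at time $T$, and hence $|\mathrm{Rm}|\le C(k,\Lambda)$. The Chern–Gauss–Bonnet formula at time $T$ gives $2\le C(k,\Lambda)\,w$. ∎

The relation between volume growth and average curvature under $\sec^{\mathbb C}\ge0$ is studied in [CL], and we claim no priority for the next statement. We prove it because our hypothesis holds only at one base point and along a sequence of radii. The use of closed manifolds built from a convex exhaustion follows [CW].

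**Proposition 5.2.** *If $M$ is contractible, $\sec^{\mathbb C}\ge0$, and $\liminf_{r\to\infty} Q(p,r)<\infty$, then $\operatorname{AVR}(M)>0$.*

*Proof.* Taking a product with $\mathbb R$ preserves the hypotheses and does not affect the conclusion. So assume that $n\ge5$ is odd.

Choose $\Lambda$ such that $Q(p,10r)\le\Lambda$ for arbitrarily large $r$. Fix one such large $r$, and rescale so that $r=1$. Put $v=|B_1|$. Below, $c$ and $C$ depend only on $n$ and $\Lambda$. We have $\int_{B_{10}}R\le Cv$, and it suffices to prove $v\ge c$.

*Step 1: level sets.* As $r$ is large, $0.99\,d\le b\le d$ outside $B_{1/2}$, and (4.2) holds there. By (4.1), two subgradients of $b$ at the same point of this region have inner product at least $0.9$. So (4.3) gives, for all large $i,j$,
$$|\nabla b_j|\le2\ \text{ on }B_{10},\qquad\langle\nabla b_i,\nabla b_j\rangle\ge\tfrac12\ \text{ and }\ Zb_j>0\ \text{ on }\{1\le d\le10\}.\tag{5.2}$$
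We take level and sublevel sets of $b_j$ inside $B_{10}$. For $2\le s\le8$, the set $\Sigma_s=\{b_j=s\}$ is a smooth closed hypersurface.

The flow of $-Z$ decreases $b$ at rate at least $1/2$ and crosses $\Sigma_s$ transversally inward. It therefore deformation retracts $M$ onto $\{b_j\le s\}$. This compact domain is thus contractible. By Lefschetz duality, $\Sigma_s$ is a homology sphere. In particular it is connected and has Euler characteristic $2$.

Along the flow of $-\nabla b_j/|\nabla b_j|^2$, a vector $Y$ tangent to the level sets satisfies
$$\frac d{dt}|Y|^2=-\frac{2\,\nabla^2b_j(Y,Y)}{|\nabla b_j|^2}\le4\delta_j|Y|^2.\tag{5.3}$$
So, for large $j$, the projection $\pi_s:\{s\le b_j\le8\}\to\Sigma_s$ along flow lines has $|d\pi_s|\le2$. We claim that
$$\operatorname{diam}\Sigma_s\le C,\qquad|\Sigma_s|\ge cv\qquad(3\le s\le4),\tag{5.4}$$
where the diameter is intrinsic.

For the first bound, cover $\Sigma_6$ by at most $C$ balls of $M$ of radius $1/2$ centered on $\Sigma_6$. Their images under $\pi_s$ cover the connected manifold $\Sigma_s$, and each has intrinsic diameter at most $2$.

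For the second bound, note that $\{2\le b_j\le3\}$ contains $B(\gamma(5/2),1/4)$ for any ray $\gamma$ from $p$. The coarea formula gives $\int_2^3|\Sigma_t|\,dt\ge cv$. Also $|\Sigma_t|\le2^{n-1}|\Sigma_s|$ for $2\le t\le s$. This proves (5.4).

*Step 2: total curvature.* Put $W=\nabla^2b_j+g\ge0$. Integrating $\operatorname{tr}W$ against a cutoff in $B_7$ gives $\int_{B_6}|\nabla^2b_j|\le Cv$. Next integrate Bochner's identity
$$2\sigma_2(\nabla^2b_j)=\operatorname{Ric}(\nabla b_j,\nabla b_j)+\operatorname{div}\big(\Delta b_j\nabla b_j-\nabla^2b_j(\nabla b_j)\big)$$
against a cutoff that equals $1$ on $B_5$ and vanishes outside $B_6$. Since
$$0\le\sigma_2(W)\le\sigma_2(\nabla^2b_j)+C|\nabla^2b_j|+C,$$
we obtain $\int_{B_5}\sigma_2(W)\le Cv$. By the coarea formula, there is $s_j\in[3,4]$ such that $N_j=\Sigma_{s_j}$ satisfies
$$\int_{N_j}\big(1+R_g+\sigma_2(W)\big)\le Cv.\tag{5.5}$$

*Step 3: restoring convexity.* Fix one large $i$, and set $g_j=e^{4\delta_jb_i}g$. Then $g_j\to g$ in $C^2$ on $B_{10}$ as $j\to\infty$. The second fundamental form of $N_j$ with respect to $g_j$ is
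$$\frac{e^{2\delta_jb_i}}{|\nabla b_j|}\Big(\nabla^2b_j+2\delta_j\langle\nabla b_i,\nabla b_j\rangle g\Big)\Big|_{TN_j}.$$
By (5.2), it lies between $0$ and $CW|_{TN_j}$. A nonnegative second fundamental form contributes a nonnegative curvature operator to the Gauss equation. Hence $h_j=g_j|_{N_j}$ satisfies
$$\sec^{\mathbb C}_{h_j}\ge-o(1),\qquad R_{h_j}\le C\big(1+R_g+\sigma_2(W)\big).$$
By (5.4) and (5.5), a subsequence satisfies the hypotheses of Lemma 5.1, with $C$ in place of $\Lambda$ and with $cv\le w\le Cv$. Therefore $v\ge c$. ∎

**Proof of Theorem B(a).** Suppose $M$ is noncompact and not flat. Pass to the universal cover, and write $M=S\times F$ by (F1).

If $S$ is not a point, it is compact and simply connected, hence not flat. Choose $x\in S$ with $R_S(x)>0$. Then (P) along $\{x\}\times F$ gives $\operatorname{Ric}_F\ge\varepsilon R_S(x)g_F$. By Myers' theorem this is impossible, since $F$ is complete and noncompact.

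So $M$ is contractible. Lemma 4.2 and Proposition 5.2 give $\operatorname{AVR}(M)>0$, contradicting (4.6). ∎

## 6. Proof of Theorem B(b)

Suppose $M$ is noncompact, $n$ is odd, $\sec>0$, and (P) holds. Then $M$ is diffeomorphic to $\mathbb R^n$ [CG], and $\operatorname{AVR}(M)=0$ by (4.6).

We will find a locally length-minimizing closed geodesic on a convex hypersurface of $M$. Synge's lemma rules this out, as in Klingenberg's injectivity radius estimate. Even-dimensional level sets also underlie the odd-dimensional gap theorem of [ESS].

**Choice of scale.** Put $v=2^{-n-1}\omega_n$. For large $L$, let $s>0$ be the smallest radius such that $|B(z,s)|\le vs^n$ for some $z\in\{b=L\}$. Fix such a point $z$. Then $|B(x,s)|\ge vs^n$ for all $x\in\{b=L\}$. Since $V(3L)=o(L^n)$, we have $s=o(L)$.

Rescale the metric, together with $b$ and $L$, so that $s=1$. We still have $L\to\infty$. Let $U=\{|b-L|\le6\}$. By (4.2), every point of $U$ lies within distance $12$ of $\{b=L\}$. Volume comparison, (3.2) and (4.5) therefore give, uniformly for $x_0\in U$,
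$$|B(x_0,1)|\ge c(n),\qquad\int_{B(x_0,1)}\mathcal E(x,20)\,dx=o(1)\quad\text{as }L\to\infty.\tag{6.1}$$
We take $L$ large. Call a loop in $U$ of length at most $3$ *essential* if it is not $10$-contractible.

**Step 1: there is an essential loop of length at most $2$ in $B(z,2)$.** By (6.1), choose $x\in B(z,1)$ with $\mathcal E(x,20)<\omega_n/4$. We have $|B(x,1)|\le|B(z,2)|\le\omega_n/2$. So (3.1) gives
$$\int_M\big(N_0(x,y;1)-N_1(x,y;20)\big)\,dy>|B(x,1)|.$$
Hence $N_0(x,y;1)\ge N_1(x,y;20)+2$ at some regular value $y$ of $\exp_x$. By (M1), there are geodesics $\gamma_0,\gamma_1$ from $x$ to $y$, of length at most $1$, which are not $20$-homotopic. The loop $\gamma_0\gamma_1^{-1}$ is essential. Otherwise $\gamma_0\sim\gamma_0\gamma_1^{-1}\gamma_1\sim\gamma_1$ would be an $11$-homotopy.

**Step 2: being essential is locally constant in the uniform topology on loops in $U$ of length at most $3$.** Let $c$ be such a loop, based at $x_0$, and suppose it is $10$-contractible. We first show that it is $7$-contractible.

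By (6.1) and (3.1), there are $x,y\in B(x_0,1)$ such that $y$ is a regular value of $\exp_x$ and $N_1(x,y;20)=0$. Let $a$ and $a'$ be minimizing paths from $x$ to $x_0$ and from $x_0$ to $y$. The paths $aca'$ and $aa'$ are $12$-homotopic. By (M2), each is $5$-homotopic to a geodesic of index zero. By (M1), these two geodesics coincide. So $aca'$ and $aa'$ are $5$-homotopic. Attaching $a^{-1}$ and $a'^{-1}$ shows that $c$ is $7$-contractible.

Now let $c'$ be another loop in $U$ of length at most $3$. Suppose its uniform distance from $c$ is smaller than both $1/2$ and the injectivity radius on $U$. Let $\sigma_t$ be the minimizing geodesic from $c'(t)$ to $c(t)$, for $0\le t\le1$. The loops
$$c'|_{[0,t]}\;\sigma_t\;c|_{[t,1]}\;\sigma_0^{-1}$$
show that $c'$ is $7$-homotopic to $\sigma_0c\sigma_0^{-1}$. Hence $c'$ is $8$-contractible. The roles of $c$ and $c'$ can be exchanged, which proves the claim.

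**Step 3: a convex hypersurface.** Since $\sec>0$, the function $e^b$ has a positive lower Hessian bound on every compact set [GW]. We recall why. At $x$, the function $b_\gamma$ is supported from below by $b_\gamma(x)+t-d(\cdot,\sigma(t))$, where $\sigma$ is an asymptotic ray from $x$. For large $t$, second variation shows that the Hessian of this support function is positive on $\sigma'(0)^\perp$, uniformly in $\gamma$ and locally uniformly in $x$. Exponentiation gives positivity in the remaining direction. The bound passes to the supremum over $\gamma$.

By convolution, there is a smooth positive function $f$ near the compact totally convex set $\{b\le L+10\}$ with
$$\nabla^2f>0,\qquad|\log f-b|\le1.$$
We work within this set. The only critical point of $f$ is its minimum, where $\log f\le1$. The shell $\{|\log f-L|\le4\}$ therefore has no critical points. It lies in $U$ and contains $B(z,2)$.

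Its inner boundary $\Sigma=\{\log f=L-4\}$ is closed, orientable and even-dimensional. By the Gauss equation, $\Sigma$ has positive sectional curvature.

**Step 4: contradiction.** As in (5.3), projection along $-\nabla f$ onto a sublevel set of $f$ does not increase length. Lowering the level continuously deforms the loop from Step 1 into $\Sigma$, through loops in the shell of length at most $2$. By Step 2, the resulting loop is essential.

By Arzelà–Ascoli and Step 2, there is a shortest essential loop $c$ in $\Sigma$. It is nonconstant and has length at most $2$. By Step 2 again, it minimizes length among all uniformly nearby loops in $\Sigma$. So $c$ is a smooth closed geodesic of $\Sigma$ with nonnegative second variation.

Since $\Sigma$ is orientable and even-dimensional, $c$ has a periodic parallel unit normal field. Since $\Sigma$ has positive curvature, the second variation along this field is negative. This contradiction completes the proof of Theorem B. ∎
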